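\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\Fix{\mathfrak F}
\def\m{\mathfrak m}
\def\Fr{\mathrm{Fr}}
\def\loc{\mathrm{loc}}

\begin{document}

\title[The Conley and Hofer--Zehnder conjectures for $\C^*$-manifolds]{Equivariant Floer theory and the Conley and Hofer--Zehnder conjectures for symplectic $\C^*$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Conley and Hofer--Zehnder conjectures on Calabi--Yau symplectic $\C^*$-manifolds, for Hamiltonian diffeomorphisms that are irrational rotations at infinity. In both cases there are at least $cp$ orbits of minimal period $p$ for every large prime $p$, and their mean indices per unit time accumulate on a set of positive measure. For non-degenerate maps we obtain the same growth rate in Shelukhin's theorem on closed monotone manifolds.
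\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Ritter and \v{Z}ivanovi\'c \cite{RZ1,RZ2,RZ3} developed Floer theory for symplectic $\C^*$-manifolds. These non-compact spaces include conical symplectic resolutions, moduli spaces of Higgs bundles, crepant resolutions of quotient singularities, and semiprojective toric manifolds. Their computations concern functions of the moment map, whose dynamics is known in advance, and the equivariant theory of \cite{RZ3} is in characteristic zero. Our goal is to find the periodic orbits of arbitrary Hamiltonians on these spaces. The main tool is equivariant Floer theory in characteristic $p$.

Two conjectures have guided this question on closed manifolds. The {\bf Conley conjecture} predicts that, on many manifolds, every Hamiltonian diffeomorphism has infinitely many periodic points. It holds in the aspherical and Calabi--Yau cases \cite{SZ,FH,Hi,Gi,GG1,He}. The {\bf Hofer--Zehnder conjecture} \cite{HZ} predicts infinitely many periodic points as soon as there are more fixed points than the topology requires. It holds for the sphere \cite{Fr}, and under semisimplicity assumptions on quantum cohomology \cite{Sh1,AL,BX1}. See \cite{BSWX} for recent work on general closed manifolds. On $\C^n$, there are results for compactly supported maps \cite{Vi} and for maps that are linear at infinity \cite{Ab,Gu,Ma}.

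These results do not cover the spaces above, which are rarely convex at infinity and whose quantum cohomology is often a local ring. There is also a quantitative problem. The Poincar\'e--Birkhoff theorem gives a twist map a number of $p$-periodic orbits that is linear in $p$. As far as we know, in dimension above two the existing proofs of the two conjectures only guarantee a bounded number of orbits for each prime period.

\subsection{The Conley and Hofer--Zehnder conjectures}
Let $Y$ be a symplectic $\C^*$-manifold of real dimension $2n$ with $c_1(Y)=0$; the definition is recalled in Section \ref{conv}. Let $H$ be the moment map, normalised by $\min H=0$. Let $\varphi_t$ be its flow, of period one, and $\Fix$ its fixed locus. The sum of the weights of the action at a point of $\Fix$ is an integer $\mu\geq 1$, independent of the point.

Let $G:S^1\times Y\to\R$ be any Hamiltonian which equals $\lambda H$ outside a compact set, where $\lambda>0$ is irrational. We call its time-one map $\psi$ a {\bf rotation at infinity}. A $k$-periodic point is {\bf contractible} if its trajectory over $[0,k]$ is contractible. It then has a {\bf mean index} $\Delta\in\R$, normalised so that the rotation of $\C$ through the angle $2\pi s$ has mean index $2s$. When $\psi$ has finitely many fixed points, put
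$$
N(\psi):=\sum_x \dim_{\Q} HF^*_{\loc}(\psi,x;\Q),
$$
where the sum of local Floer cohomologies is over the contractible fixed points. A non-degenerate point contributes $1$.

\begin{thm}\label{main}
Let $\psi$ be a rotation at infinity with finitely many fixed points. Assume that
\begin{enumerate}
\item the fixed locus $\Fix$ of the $\C^*$-action is not finite, or
\item $N(\psi)>\dim H^*(Y;\Q)$.
\end{enumerate}
Then there is $c>0$ such that, for every sufficiently large prime $p$, the map $\psi$ has at least $cp$ contractible periodic orbits of minimal period $p$, with pairwise distinct mean indices.
\end{thm}

No non-degeneracy is assumed. Case (1) is the Conley conjecture for these maps, and case (2) is the Hofer--Zehnder conjecture. The hypothesis cannot be dropped: when $\Fix$ is finite, the only periodic points of $\varphi_\lambda$ are the $\dim H^*(Y;\Q)$ points of $\Fix$.

\begin{cor}\label{rigid}
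Suppose a rotation at infinity $\psi$ has finitely many periodic points. Then $\Fix$ is finite, and $N(\psi^k)=|\Fix|$ for all $k\geq 1$. Every contractible fixed point with $HF^*_{\loc}(\psi,x;\Q)\neq0$ has mean index $2\lambda\mu$, like the fixed points of $\varphi_\lambda$.
\end{cor}

\subsection{The distance from the rotation, and the rotation set}
Theorem \ref{main} comes from an inequality that holds for every rotation at infinity. In Section \ref{defdelta} we define a number $\delta_p(G)\geq 0$. It measures how far the action filtration on the Floer cohomology of $G$ over $\F_p$ is from that of $\lambda H$, and it involves only $1$-periodic orbits. Define
$$
n_p(G):=\#\{j\in\Z:\ [j,j+1)\text{ contains the mean index of a contractible fixed point of }\psi^p\}.
$$
Choose $R$ so that $\{H<R\}$ contains $\Fix$ and the support of $G-\lambda H$.

\begin{thm}\label{ineq}
For every sufficiently large prime $p$, and for every odd prime if $Y$ is simply connected,
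$$
p\,\delta_p(G)\ \leq\ 32(n+1)^2R\,\big(n_p(G)+1\big).
$$
\end{thm}

Mean indices grow at most linearly with the period, so $n_p(G)=O(p)$. In the situations of Theorem \ref{main}, $n_p(G)$ therefore has exact order $p$. Define the {\bf rotation set} $\mathrm{Rot}(G)\subset\R$ as the closure of the set of ratios $\Delta/k$, over all $k$ and all contractible $k$-periodic points.

\begin{cor}\label{measure}
The Lebesgue measure of $\mathrm{Rot}(G)$ is at least $\limsup_p\delta_p(G)/(32(n+1)^2R)$. It is positive under the hypotheses of Theorem \ref{main}.
\end{cor}

\subsection{Closed monotone manifolds}
A variant of the argument improves Shelukhin's theorem \cite{Sh1} from one orbit per prime to linearly many.

\begin{thm}\label{closed}
Let $M$ be a closed monotone symplectic manifold whose even quantum cohomology over the rational Novikov field is semisimple, for example $\C P^n$. Let $\psi$ be a Hamiltonian diffeomorphism all of whose iterates are non-degenerate, with more than $\dim H^*(M;\Q)$ contractible fixed points. Then there is $c>0$ such that $\psi$ has at least $cp$ periodic orbits of minimal period $p$, for every sufficiently large prime $p$.
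\end{thm}

\subsection{Simple examples}
\begin{ex}
Let $Y=T^*\C P^1$. For the action on the fibres, $\Fix=\C P^1$, so every rotation at infinity has infinitely many periodic points. The twisted action considered in \cite{RZ3} has two fixed points. For that action, a rotation at infinity whose iterates are non-degenerate has either two or infinitely many periodic points.
\end{ex}

\begin{ex}
Case (1) applies to the fibrewise action on the cotangent bundle of a flag variety, or on the canonical bundle of a Fano manifold, of positive dimension. It also applies to moduli spaces of stable Higgs bundles of coprime rank and degree, in genus at least two.
\end{ex}

\begin{ex}
Let $Y=\mathrm{Hilb}^m(\C^2)$, with the action induced by the weights $(1,m+1)$. Then $\Fix$ is the set of monomial ideals. For a rotation at infinity whose iterates are non-degenerate, the number of periodic points is either infinite or equal to the number of partitions of $m$.
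\end{ex}

\subsection{Overview of the proof}
We work over the valuation ring of the Novikov field, and combine three facts.

First, changing a Hamiltonian inside $\{H<R\}$ moves its Floer complex by an amount bounded in terms of $n$ and $R$ alone. The reason is that the unit dies at a finite slope, which is the mechanism behind $SH^*(Y)=0$ in \cite{RZ1}. Second, the $\Z/p$-Tate complex of the $p$-th iterate reproduces the time-one complex with all actions multiplied by $p$. Third, the Tate complex is assembled from infinitely many copies of the ordinary Floer complex. Each copy costs a bounded amount, and we show that one only pays for copies that correspond to degrees containing periodic orbits. Theorem \ref{ineq} follows. The localisation theorem of \cite{RZ3} then identifies the complex of the rotation, which gives a lower bound for $\delta_p$.

\begin{rmk}[Earlier ideas]
The second fact is due to Seidel \cite{Se} and Shelukhin--Zhao \cite{ShZ}. Playing it against a uniform bound on bars is Shelukhin's strategy \cite{Sh1}. \c{C}ineli--Ginzburg--G\"urel \cite{CGG} use that strategy for Reeb flows, and \cite{Sh2} relates power operations to the spectral norm. The first fact is in the spirit of \cite{GS,KS}, and its proof uses the Mayer--Vietoris argument of Varolgunes \cite{Va}. The new step is the third one, Proposition \ref{alg}. It gives the growth rate, and it handles degenerate maps without any analysis of symplectically degenerate maxima.
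\end{rmk}

\begin{rmk}[Scope]
We take the construction of the Floer operations from the literature, and Section \ref{floer} states exactly what is used. The equivariant constructions were written for closed or exact manifolds, and we explain there why they apply to $Y$. We do not treat non-compact $Y$ with $c_1(Y)\neq0$, and our counts concern prime periods only.
\end{rmk}

\section{Algebra: distances between modules over the Novikov ring}

\subsection{Basic preliminaries}
Let $\Lambda$ be the Novikov field of series $\sum a_iT^{r_i}$ with real $r_i\to\infty$. Its coefficients lie in $\F_p$ unless we say otherwise. Let $\Lambda_0$ be its valuation ring, with maximal ideal $\m$.

Every matrix over $\Lambda_0$ has a Smith normal form. Consider a complex that is free of finite rank in each degree. Each of its cohomology groups has the form
$$
M\cong\Lambda_0^h\oplus\bigoplus_{i=1}^l\Lambda_0/T^{\beta_i}\Lambda_0,\qquad\beta_i>0.
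$$
The complex is acyclic if its reduction modulo $\m$ is acyclic. For such a module $M$, put $\beta(M):=\max\beta_i$, or $0$ if there is no torsion. Put $M_\Lambda:=M\otimes\Lambda$, and let $\overline M\subset M_\Lambda$ be the image of $M$.

\begin{de}
Given an isomorphism $\kappa:M_\Lambda\to M'_\Lambda$, the {\bf distance} $D(M,M')$ is the least $r\geq|\beta(M)-\beta(M')|$ such that
$$
T^r\kappa(\overline M)\subset\overline{M'}\qquad\text{and}\qquad T^r\overline{M'}\subset\kappa(\overline M).
$$
A homomorphism $M\to M'$ is an {\bf $r$-isomorphism} if $T^r$ kills its kernel and cokernel.
\end{de}

The isomorphism $\kappa$ will be clear from the context. Write $\Fr^*M$ for the base change of $M$ along the Frobenius automorphism $T^r\mapsto T^{pr}$ of $\Lambda_0$.

\begin{lm}\label{dist}
The distance is symmetric and satisfies the triangle inequality under composition. An $r$-isomorphism $g:M\to M'$ gives $D(M,M')\leq r$. Moreover $D(\Fr^*M,\Fr^*M')=p\,D(M,M')$.
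\end{lm}
\begin{proof}
The first and last claims follow from the definition. An $r$-isomorphism becomes invertible over $\Lambda$, and $T^r\overline{M'}\subset g(\overline M)\subset\overline{M'}$. If $x\in M$ is torsion then $T^{\beta(M')}x\in\ker g$, so $\beta(M)\leq\beta(M')+r$. If $y\in M'$ is torsion then $T^ry=g(x)$ for a torsion element $x$, so $\beta(M')\leq\beta(M)+r$.
\end{proof}

\subsection{Layered complexes}
Let $A$ be a $\Z$-graded free complex over $\Lambda_0$ of finite total rank.

\begin{de}
A {\bf layered complex} over $A$ is a complex
$$
\widehat A=\bigoplus_{i\in\Z}A\,e_i,\qquad |e_i|=i,
$$
whose differential sends $xe_i$ to $\pm(dx)e_i$ plus terms in the layers $Ae_{i'}$ with $i'>i$. A {\bf layered map} is a chain map which is triangular in the same sense, and which induces a given chain map on each layer, up to sign. For an interval $I\subset\Z$, let $A_I$ be the subquotient complex formed by the layers $i\in I$.
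\end{de}

In each degree only finitely many layers are non-zero. The cone of a layered map is layered over the cone of the underlying map.

\begin{lm}\label{layers}
If $T^{r_i}$ kills $H^{j-i}(A)$ for each $i\in I$, then $T^{\sum_{i\in I}r_i}$ kills $H^j(A_I)$.
\end{lm}
\begin{proof}
The layers induce a finite filtration of $H^j(A_I)$. Its $i$-th graded piece is a subquotient of $H^{j-i}(A)$.
\end{proof}

\subsection{The comparison estimate}
In the next statement, nothing is assumed about the degrees in which the middle complex $E$ lives.

\begin{prop}\label{alg}
Let $\widehat A\to\widehat E\leftarrow\widehat B$ be layered maps. Suppose that:
\begin{enumerate}
\item $T^r$ kills the cohomology of the cones of $A\to E$ and $B\to E$;
\item $A$ is non-zero in at most $s$ degrees;
\item $B$ is supported in an interval $W$ consisting of $w$ integers.
\end{enumerate}
Then both maps are quasi-isomorphisms over $\Lambda$. For the resulting identification,
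$$
D\big(H^0(\widehat A),H^0(\widehat B)\big)\leq 4rs+2r(w+2).
$$
\end{prop}
\begin{proof}
By (1) and Lemma \ref{layers}, the maps $A_I\to E_I\leftarrow B_I$ are quasi-isomorphisms over $\Lambda$ for every interval $I$. For finite $I$ they are $r|I|$-isomorphisms on cohomology.

Let $[a,b]$ be the interval of the $w+2$ integers $i$ for which $j-i\in W$ for some $j\in\{-1,0,1\}$. Consider the zig-zag
\begin{multline}\label{zigzag}
H^0(\widehat A)\leftarrow H^0(A_{[a,\infty)})\to H^0(A_{[a,b]})\to H^0(E_{[a,b]})\\
\leftarrow H^0(B_{[a,b]})\leftarrow H^0(B_{[a,\infty)})\to H^0(\widehat B).
\end{multline}
The last two maps are isomorphisms, because the layers of $\widehat B$ outside $[a,b]$ vanish in degrees $-1,0,1$. The two middle maps are $r(w+2)$-isomorphisms.

For $m\notin W$ we have $H^m(B)=0$. By (1), $T^r$ kills $H^m(E)$, so $T^{2r}$ kills $H^m(A)$. By (2), the group $H^m(A)$ vanishes for all but at most $s$ values of $m$. Lemma \ref{layers} now shows that $T^{2rs}$ kills
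$$
H^j(A_{(-\infty,a)})\quad\text{and}\quad H^j(A_{(b,\infty)})\qquad\text{for }j=-1,0,1.
$$
By the long exact sequences, the first two maps in \eqref{zigzag} are $2rs$-isomorphisms.

The inclusions and projections in \eqref{zigzag} commute with the layered maps to $\widehat E$. So over $\Lambda$ the zig-zag composes to the identification in the statement. Lemma \ref{dist} gives the estimate.
\end{proof}

\section{Equivariant Floer theory: conventions and background}\label{floer}

\subsection{Symplectic $\C^*$-manifolds}\label{conv}
Following \cite{RZ1,RZ3}, $(Y,\omega)$ is connected and non-compact. It has a compatible almost complex structure $I$ and an $I$-holomorphic $\C^*$-action. The circle acts in a Hamiltonian way, with moment map $H$ proper and bounded below. Outside a compact set there is a proper holomorphic map $\Psi$ to the positive part of the symplectisation of a closed contact manifold, which takes $X_H$ to the Reeb field. The fixed locus $\Fix$ is a compact symplectic submanifold. Since $H$ is a perfect Morse--Bott function \cite{Ki,RZ1},
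\begin{equation}\label{perfect}
\dim H^*(Y;\Q)=\dim H^*(\Fix;\Q).
\end{equation}

A Hamiltonian is {\bf admissible} if it equals $sH+\text{constant}$ outside a compact set, for an irrational {\bf slope} $s>0$.

Outside a compact set, every Floer equation below has the form $(dv-X_H\otimes\gamma)^{0,1}=0$ with respect to $I$, for a $1$-form $\gamma$ on the domain with $d\gamma\leq0$. So $\Psi\circ v$ obeys the maximum principle, and solutions stay in a compact set, in which the almost complex structure is perturbed \cite{RZ1}. This is uniform in the auxiliary parameters, which only change the data on a compact set. Since $c_1(Y)=0$, sphere bubbling has codimension two in every parametrised moduli space \cite{HS}. These two facts replace closedness or exactness in the references below.

\subsection{The non-equivariant theory}
For admissible non-degenerate $G$, let $C(G)$ be the Floer complex freely generated over $\Lambda_0$ by the contractible $1$-orbits. Solutions are counted with weight $T^{\text{topological energy}}$, as in \cite{Va}. Write $\mathcal H(G)$ for its total cohomology, and $HF^*(G)=\mathcal H(G)_\Lambda$. The complex is $\Z$-graded as in \cite{RZ1}, with the unit in degree zero. By \cite{SZ},
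\begin{equation}\label{degree}
-\Delta(x)\leq|x|\leq 2n-\Delta(x).
\end{equation}
We use the following standard structures \cite{RZ1,Sc,Va}.

\smallskip
\noindent{\bf (F1) Continuation.} If the slope of $G'$ is at least that of $G$, there is a functorial map $\kappa:HF^*(G)\to HF^*(G')$. It is an isomorphism if the slopes agree. If $G\leq G'$, monotone homotopies define $\kappa$ over $\Lambda_0$, functorially up to chain homotopy over $\Lambda_0$. For $G'=G+a$ with $a$ constant, $\kappa=T^a$. A solution of weight $T^0$ is constant at a $1$-orbit along which the Hamiltonian does not change.

\smallskip
\noindent{\bf (F2) Product.} Let $\ell\geq0$ be an admissible, non-degenerate, time-independent Hamiltonian. Let $\rho:S^1\to[0,2]$ vanish near $0$ and have integral $1$. Suppose that
$$
G'_t>G_t+\rho(t)\,\ell\circ(\psi^t_G)^{-1},
$$
where $\psi^t_G$ is the flow of $G$. Then $\kappa:\mathcal H(G)\to\mathcal H(G')$ is the pair-of-pants product with the unit, which is a class in $H^0(C(\ell))$. The inequalities are those which make the unit and the product defined over $\Lambda_0$.

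\smallskip
\noindent{\bf (F3) Cap product.} A class $b\in H^2(Y;\Z)$ acts on $C(G)$ by counting trajectories $v$ with $v(0,0)\in Z$, where $Z$ is a properly embedded submanifold dual to $b$. The induced map $b\,\cap$ on $HF^*(G)$ is independent of $Z$ and commutes with $\kappa$.

\subsection{The $\Z/p$-equivariant theory}
Let $p$ be an odd prime. The Hamiltonian $G^{(p)}_t:=pG_{pt}$ generates $\psi^p$, and it is invariant under the time shift by $1/p$. Assume it is non-degenerate. The following constructions are due to \cite{Se,ShZ}. For versions over Novikov rings see \cite{Sh1,AL,BX2}.

\smallskip
\noindent{\bf (F4) The Tate complex.} Letting the almost complex structure depend on a point of $S^\infty$ defines the equivariant Floer complex. Inverting the equivariant parameter $u$ gives a layered complex $\widehat C(G^{(p)})$ over $C(G^{(p)})$. Here $e_0=1$, $e_1$ is the generator of $H^1(B\Z/p;\F_p)$, and $e_{i+2}=ue_i$. For $G\leq G'$ there is a layered continuation map lifting (F1). Over $\Lambda$, equivariant continuation maps exist and are functorial whenever the slope does not decrease.

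\smallskip
\noindent{\bf (F5) Localisation.} Suppose no non-contractible $1$-orbit of $G$ has a contractible $p$-fold cover. Then there is an isomorphism of $\Lambda_0$-modules
\begin{equation}\label{tate}
\Fr^*\mathcal H(G)\cong H^0\big(\widehat C(G^{(p)})\big),
\end{equation}
which commutes with continuation maps over $\Lambda$.

\begin{rmk}[Why (F5) holds on $Y$]
The Tate cohomology of $C(G)^{\otimes p}$ is, in each degree, naturally isomorphic to $\Fr^*\mathcal H(G)$, by means of $x\mapsto x^{\otimes p}$. This step is algebraic \cite{ShZ,Sh1}. The equivariant pair-of-pants product maps the Tate complex of $C(G)^{\otimes p}$ to $\widehat C(G^{(p)})$. Its domain is a $p$-fold branched cover of the cylinder, and its equation is a small, compactly supported perturbation of the pulled-back Floer equation. At infinity $\gamma$ is thus a multiple of the pull-back of $dt$, so Section \ref{conv} applies. Topological energies are non-negative, so the map is defined over $\Lambda_0$.

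Modulo $\m$, the free $\Z/p$-orbits of generators give acyclic summands on both sides. What remains is the sum, over the contractible $1$-orbits $x$, of the local products from $x^{\otimes p}$ to the $p$-fold cover of $x$. These are invertible by the local computation in \cite{Se,ShZ}. So the product is a quasi-isomorphism. Finally, pull back a continuation equation from the cylinder, and slide it past the branch point. This gives the chain homotopy needed for naturality.
\end{rmk}

\section{Structural results}

Fix $R$ with $\Fix\subset\{H<R\}$, and put
$$
K:=\{H\leq R\},\qquad c_K:=2(n+1)R.
$$

\subsection{Excision}
Let $G_-$ and $G_+$ be non-degenerate Hamiltonians. Assume that both equal $sH$ on $\{H\geq R\}$ for the same irrational $s>0$, and that $G_-<G_+$ on $\{H<R\}$. We call this an {\bf ordered pair}.

An {\bf outer term} is a smooth function $f$ on $S^1\times Y$, vanishing on $K$, for which $G_\pm+f$ are admissible and non-degenerate. Write $f<f'$ if this inequality holds on $\{H>R\}$. Along $\partial K$ the vector fields of $G_\pm+f$ equal $sX_H$. So their flows preserve $K$, and they have no $1$-orbits on $\partial K$. In particular, non-degeneracy can be arranged by a small perturbation of $f$ away from $K$. Put
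$$
Z(f):=\mathrm{Cone}\big(\kappa:C(G_-+f)\to C(G_++f)\big).
$$

\begin{lm}[Excision]\label{excision}
For outer terms $f<f'$, continuation induces a quasi-isomorphism $Z(f)\to Z(f')$, compatible with the long exact sequences of the two cones.
\end{lm}
\begin{proof}
By (F1), we have a square which commutes up to a chain homotopy over $\Lambda_0$:
$$
\begin{array}{ccc}
C(G_-+f)&\longrightarrow&C(G_++f)\\
\downarrow&&\downarrow\\
C(G_-+f')&\longrightarrow&C(G_++f').
\end{array}
$$
This defines the map of cones. It suffices to show that the total complex is acyclic modulo $\m$, where only constant solutions contribute. That complex splits into two summands, generated by the orbits inside $K$ and by those outside $K$. Inside $K$ we have $f=f'=0$, so the vertical maps are the identity on the first summand. Outside $K$ we have $G_-=G_+$, so the horizontal maps are the identity on the second. Both summands are therefore acyclic.
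\end{proof}

\subsection{The uniform bound}

\begin{lm}\label{kill}
For every outer term $f$ there is an outer term $f'>f$ such that $T^{c_K}$ kills both maps $\kappa:\mathcal H(G_\pm+f)\to\mathcal H(G_\pm+f')$.
\end{lm}
\begin{proof}
Choose an irrational $\nu\in(n,n+1)$. Let $g$ be a compactly supported function with $|g|\leq1$ which restricts to a Morse function on $\Fix$. For small $\eta>0$, put $\ell:=\nu H+\eta(g+1)\geq0$. Its $1$-orbits are non-degenerate constant orbits near $\Fix$. Their mean indices are close to $2\nu\mu>2n$. By \eqref{degree} they have negative degree, so $H^0(C(\ell))=0$.

We may assume $2\ell<c_K$ on $K$. The flows $\psi^t_\pm$ of $G_\pm+f$ preserve $K$, so $\rho(t)\,\ell\circ(\psi^t_\pm)^{-1}<c_K$ on a neighbourhood of $K$. At infinity this function is bounded by a linear function of $H$. Hence there is an outer term $f'>f$ with
$$
G_\pm+f'+c_K\ >\ G_\pm+f+\rho(t)\,\ell\circ(\psi^t_\pm)^{-1}
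$$
everywhere. By (F2), the map $\mathcal H(G_\pm+f)\to\mathcal H(G_\pm+f'+c_K)$ vanishes. By (F1), this map is $T^{c_K}\kappa$.
\end{proof}

\begin{prop}\label{cone}
For every ordered pair, of any slope, $T^{2c_K}$ kills the cohomology of the cone of $C(G_-)\to C(G_+)$.
\end{prop}
\begin{proof}
Apply Lemma \ref{kill} twice, to get outer terms $0<f_1<f_2$. Let $z\in H^*(Z(0))$, and let $z_1,z_2$ be its images in the cohomology of $Z(f_1),Z(f_2)$. The connecting map sends $z_1$ into the image of $\mathcal H(G_-)\to\mathcal H(G_-+f_1)$, which is killed by $T^{c_K}$. So $T^{c_K}z_1$ comes from $\mathcal H(G_++f_1)$. The image of that module in $\mathcal H(G_++f_2)$ is also killed by $T^{c_K}$. Thus $T^{2c_K}z_2=0$. By Lemma \ref{excision}, $T^{2c_K}z=0$.
\end{proof}

\subsection{The distance from the rotation}\label{defdelta}
For Hamiltonians of equal slope, distances are always measured using the continuation isomorphism. Suppose $|G'-G''|\leq\eta$. Then
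$$
G'\leq G''+\eta\leq G'+2\eta\leq G''+3\eta.
$$
By (F1), $\mathcal H(G')\to\mathcal H(G''+\eta)$ is a $2\eta$-isomorphism. Hence $D(\mathcal H(G'),\mathcal H(G''))\leq3\eta$, and the following limit exists.

\begin{de}
Let $G=\lambda H$ outside a compact set. Its {\bf distance from the rotation} is
$$
\delta_p(G):=\lim D\big(\mathcal H(G'),\mathcal H(G_0)\big),
$$
where $G'$ and $G_0$ are non-degenerate admissible Hamiltonians converging uniformly to $G$ and $\lambda H$ respectively, and the coefficient field is $\F_p$.
\end{de}

\subsection{Proof of Theorem \ref{ineq}}
The $1$-orbits of $G$ form a compact set of loops, so they represent finitely many free homotopy classes. Discard the finitely many primes that occur as orders of these classes. For any other odd prime $p$, the hypothesis of (F5) holds for all small perturbations of $G$ and of $\lambda H$. Fix such a $p$.

Choose $G'$ and $G_0$ that are $C^\infty$-close to $G$ and $\lambda H$, and have non-degenerate $p$-th iterates. The perturbations can be supported in the interior of $K$. Choose $G_+$, also with non-degenerate $p$-th iterate, so that $(G',G_+)$ and $(G_0,G_+)$ are ordered pairs. Their $p$-th iterates are again ordered pairs, of slope $p\lambda$ and \emph{for the same set $K$}. We apply Proposition \ref{alg} to
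$$
\widehat C(G'^{(p)})\longrightarrow\widehat C(G_+^{(p)})\longleftarrow\widehat C(G_0^{(p)}).
$$
By Proposition \ref{cone}, its first hypothesis holds with $r=2c_K$.

By compactness and continuity of the mean index, we may assume that the mean index of every generator of $C(G'^{(p)})$ differs by less than $1$ from that of a contractible fixed point of $\psi^p$. If the latter lies in $[j,j+1)$, then \eqref{degree} puts the degree of the generator in $(-j-2,-j+2n+1)$. So the second hypothesis holds with $s=(2n+2)n_p(G)$. Likewise, the generators of $C(G_0^{(p)})$ have mean indices within $1$ of $2p\lambda\mu$. So the third hypothesis holds with $w=2n+3$.

By (F4), the identification in Proposition \ref{alg} is the equivariant continuation map from $G'^{(p)}$ to $G_0^{(p)}$. By (F5) and Lemma \ref{dist},
\begin{align*}
p\,D\big(\mathcal H(G'),\mathcal H(G_0)\big)
&=D\big(H^0(\widehat C(G'^{(p)})),H^0(\widehat C(G_0^{(p)}))\big)\\
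&\leq 8c_K(2n+2)\,n_p(G)+4c_K(2n+5)\\
&\leq 32(n+1)^2R\,\big(n_p(G)+1\big).
\end{align*}
Now let the perturbations tend to zero.\qed

\section{Periodic orbits}

\subsection{The low-energy part of the complex}\label{low}
Let $G$ have finitely many $1$-orbits, or let $G=\lambda H$. Fix small disjoint isolating neighbourhoods of the orbits, or of the components of $\Fix$. We recall the construction of local Floer cohomology \cite{GG2,Sh1,Po,RZ1}.

There is $\epsilon>0$ with the following property. For every non-degenerate $G'$ sufficiently close to $G$, each Floer trajectory of energy less than $2\epsilon$ stays in one of the neighbourhoods. These trajectories form the local Floer complexes, which are defined over $\Z$. The number $\epsilon$ comes from Gromov compactness, so \emph{it does not depend on the coefficient field}. The energy of a local trajectory is the difference of the local actions of its ends, and these actions tend to zero as $G'\to G$.

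Rescale each generator by the corresponding power of $T$. We obtain a complex $C'\subset C(G')_\Lambda$ of free $\Lambda_0$-modules, with differential
\begin{equation}\label{dloc}
d=d_{\loc}+T^\epsilon d',
\end{equation}
where $d_{\loc}$ has integer entries and $d'$ has entries in $\Lambda_0$. The distance between $H^*(C')$ and $\mathcal H(G')$ tends to zero as $G'\to G$. So $\delta_p$ can be computed with the rescaled complexes.

For $G=\lambda H$ we use a Morse perturbation along $\Fix$, and write $C_0'$ for the rescaled complex. Then $d_{\loc}$ is the Morse differential of $\Fix$. Modulo $\m$, the cap product with $b$ induces the cup product with $b|_{\Fix}$.

\begin{lm}\label{gap}
Work over any coefficient field. Let $N'=\dim H^*(d_{\loc})$ and $h=\dim_\Lambda HF^*(G')$. Then $N'\geq h$. If $N'>h$, then $\beta(H^*(C'))\geq\epsilon$. If $N'=h$, then $H^*(C')$ is free, and its reduction modulo $\m$ is $H^*(d_{\loc})$.
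\end{lm}
\begin{proof}
The invariant factors of $d$ with exponent less than $\epsilon$ are determined by $d$ modulo $T^\epsilon$. By \eqref{dloc} they are all units, and there are $\operatorname{rank}d_{\loc}$ of them. The number of other non-zero invariant factors is $\operatorname{rank}d-\operatorname{rank}d_{\loc}=(N'-h)/2$.
\end{proof}

\subsection{The complex of the rotation}
The next lemma is a consequence of the localisation theorem of \cite{RZ3}.

\begin{lm}\label{rot}
Work over $\Q$, or over $\F_p$ for a prime $p$ such that $H^*(\Fix;\Z)$ has no $p$-torsion. Then Floer cohomology at any irrational slope $\lambda>0$ has dimension $\dim H^*(Y;\Q)$. The module $H^*(C'_0)$ is free, and its reduction modulo $\m$ is the cohomology of $\Fix$.
\end{lm}
\begin{proof}
First take rational coefficients, and use the $S^1$-equivariant theory of \cite{RZ3} with the free weight $(0,1)$. By equivariant formality and the injectivity theorem there, the finitely generated $\Lambda[\![u]\!]$-module $E^-HF^*(H_\lambda)$ contains a free submodule of rank $\dim H^*(Y;\Q)$. Its quotient by $u$ embeds in $HF^*(H_\lambda)$, by the long exact sequence relating the two theories. So $h\geq\dim H^*(Y;\Q)$.

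The Floer differential has integer coefficients, and its rank can only drop modulo $p$. So the same inequality holds over $\F_p$. On the other hand, $N'=\dim H^*(Y;\Q)$ by \eqref{perfect} and the assumption on $p$. Lemma \ref{gap} gives $N'=h$ and the remaining claims.
\end{proof}

\subsection{Lower bounds for the distance}

\begin{prop}\label{lower}
Under the hypotheses of Theorem \ref{main}, there is $\epsilon>0$ such that $\delta_p(G)\geq\epsilon/2$ for all sufficiently large primes $p$.
\end{prop}
\begin{proof}
Take $p$ large enough for Lemma \ref{rot} to apply. Put $M=H^*(C')$ and $M_0=H^*(C'_0)$.

\emph{Case (2).} By universal coefficients, the total local Floer cohomology over $\F_p$ has dimension $N'\geq N(\psi)$. By hypothesis and Lemma \ref{rot}, this exceeds $h=\dim H^*(Y;\Q)$. So $\beta(M)\geq\epsilon$ by Lemma \ref{gap}, whereas $\beta(M_0)=0$. Hence $D(M,M_0)\geq\epsilon$.

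\emph{Case (1).} Let $F\subset\Fix$ be a component of positive dimension. It is a closed symplectic manifold, so $[\omega]|_F\neq0$. Hence some $b\in H^2(Y;\Z)$ restricts to a non-torsion class on $F$. For large $p$ the restriction is non-zero in $H^2(F;\F_p)$. By Lemma \ref{rot}, the operator $b\,\cap$ on $M_0$ reduces modulo $\m$ to a non-zero cup product. That is,
\begin{equation}\label{nonzero}
b\cap\overline{M_0}\not\subset\m\,\overline{M_0}.
\end{equation}

Choose the submanifold $Z$ in (F3) to avoid the finitely many fixed points of $\psi$. Choose the isolating neighbourhoods so small that $v(0,0)\notin Z$ for every local trajectory $v$. These choices, and the resulting $\epsilon$, do not depend on $p$. The chain map $b\,\cap$ on $C'$ is then divisible by $T^\epsilon$, so $b\cap\overline M\subset T^\epsilon\overline M$.

Identify $M_\Lambda$ with $(M_0)_\Lambda$ by continuation, which commutes with $b\,\cap$. For $r=D(M,M_0)$ we obtain
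$$
b\cap\overline{M_0}\ \subset\ T^{-r}\,b\cap\overline M\ \subset\ T^{\epsilon-r}\,\overline M\ \subset\ T^{\epsilon-2r}\,\overline{M_0}.
$$
By \eqref{nonzero}, $r\geq\epsilon/2$.

In both cases, the claim follows by letting the perturbations tend to zero.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{ineq} and Proposition \ref{lower}, for all large primes $p$,
$$
n_p(G)\ \geq\ \frac{\epsilon\,p}{64(n+1)^2R}-1.
$$
Choose a contractible fixed point of $\psi^p$ for each interval counted by $n_p(G)$. The mean index is constant along an orbit, so these points lie on distinct orbits. At most $|\mathrm{Fix}(\psi)|$ of them are fixed by $\psi$. The others have minimal period $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{measure}]
All periodic points lie in $K$. Since $c_1(Y)=0$, mean indices can be computed with a global trivialisation of a power of the canonical bundle. So $|\Delta|/k$ is bounded, and $\mathrm{Rot}(G)$ is compact. Divide the intervals counted by $n_p(G)$ by $p$. They are disjoint, and they lie in the $1/p$-neighbourhood of $\mathrm{Rot}(G)$. That neighbourhood therefore has measure at least $n_p(G)/p$. As $p\to\infty$, its measure tends to that of $\mathrm{Rot}(G)$. Now apply Theorem \ref{ineq} and Proposition \ref{lower}.
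\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
Each iterate $\psi^k$ is a rotation at infinity, of slope $k\lambda$. By Theorem \ref{main}, $\Fix$ is finite and $N(\psi^k)\leq\dim H^*(Y;\Q)=|\Fix|$. Lemmas \ref{gap} and \ref{rot} over $\Q$ give the opposite inequality.

By Lemma \ref{gap}, the local Floer cohomologies of $\psi^k$ are then supported in the degrees in which Floer cohomology at slope $k\lambda$ is non-zero. These degrees lie within a bounded distance of $-2k\lambda\mu$. If $HF^*_{\loc}(\psi,x;\Q)\neq0$, then $HF^*_{\loc}(\psi^k,x;\Q)\neq0$ for all large primes $k$, by \cite{GG2}. By \eqref{degree}, this group is supported in $[-k\Delta(x),2n-k\Delta(x)]$. Letting $k\to\infty$ gives $\Delta(x)=2\lambda\mu$.
\end{proof}

\section{The closed monotone case}

We now prove Theorem \ref{closed}. The Floer complexes over $\Lambda_0$ are only $\Z/2$-graded here, so we count orbits instead of degrees.

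For a matrix $d$ over a Novikov ring, let $\tau(d)$ be the sum of the exponents of its non-zero invariant factors. It equals the least valuation of a minor of size $\operatorname{rank}d$. Let $G$ generate $\psi$, let $d_G$ be its Floer differential over $\F_p$, and put $C=C(G^{(p)})$. The equivariant differential is a matrix $d(u)$ on the generators $xe_0,xe_1$. Its entries are Novikov series of non-negative valuation, with coefficients in $\F_p[\![u]\!]$. The matrix $d(0)$ is the differential of the two-layer complex $C_{[0,1]}$.

\subsection{Input from Shelukhin's theorem}
Let $h=\dim H^*(M;\Q)$. The following hold for all sufficiently large $p$, by \cite{Sh1} (see also \cite{AL}).
\begin{enumerate}
\item[(S1)] There is a constant $B$, independent of $p$, such that $\beta(\mathcal H(G''))\leq B$ for every non-degenerate Hamiltonian $G''$ on $M$. This is where semisimplicity is used.
\item[(S2)] Over the coefficient field $\F_p(\!(u)\!)$, the cohomology of $d(u)$ has rank $2h$, and $\tau(d(u))=2p\,\tau(d_G)$. This is the counterpart of (F5).
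\end{enumerate}

\subsection{Proof of Theorem \ref{closed}}
Take $p$ so large that also $\dim H^*(M;\F_p)=h$. There are more than $h$ contractible fixed points, so $d_G\neq0$. Hence $\tau(d_G)\geq\epsilon$, where $\epsilon>0$ is the least energy of a non-constant Floer trajectory of $G$.

Consider the long exact sequence of the two layers,
$$
H^*(C)\xrightarrow{\ \partial\ }H^*(C)\longrightarrow H^*(C_{[0,1]})\longrightarrow H^*(C)\xrightarrow{\ \partial\ }H^*(C).
$$
It shows that $H^*(C_{[0,1]})$ has rank at most $2h$, with equality exactly when $\partial$ vanishes over $\Lambda$. Setting $u=0$ cannot increase the rank of $d(u)$, so by (S2) equality holds. Thus $d(0)$ and $d(u)$ have the same rank. Setting $u=0$ cannot decrease the valuation of a minor, so
\begin{equation}\label{taulow}
\tau(d(0))\geq\tau(d(u))\geq2p\epsilon.
\end{equation}

Let $z\in H^*(C_{[0,1]})$ be torsion. By (S1), $T^Bz$ is the image of some $y\in H^*(C)$. Since $\partial$ vanishes over $\Lambda$, the class $y$ is torsion, so $T^By=0$. Thus every non-zero invariant factor of $d(0)$ has exponent at most $2B$.

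Let $m$ be the number of $\psi$-orbits of contractible fixed points of $\psi^p$. Modulo $\m$ only constant solutions contribute, so
$$
d(0)(xe_0)=\pm(x-\sigma x)e_1,\qquad d(0)(xe_1)=0.
$$
Here $\sigma$ is the time shift by $1/p$, which acts on the generators as a signed permutation. On each orbit, $1-\sigma$ has corank at most one. So $C_{[0,1]}/\m$ has cohomology of dimension at most $2m$. Each non-zero invariant factor of positive exponent contributes two to this dimension, so there are at most $m$ of them. Therefore $\tau(d(0))\leq2Bm$.

Together with \eqref{taulow}, this gives $m\geq p\epsilon/B$. All but $|\mathrm{Fix}(\psi)|$ of these orbits have minimal period $p$.\qed

\begin{thebibliography}{99}
\small
\bibitem{Ab} A. Abbondandolo, \emph{Morse theory for Hamiltonian systems}, Chapman \& Hall/CRC, 2001.
\bibitem{AL} M. S. Atallah and H. Lou, \emph{On the Hofer--Zehnder conjecture for semipositive symplectic manifolds}, arXiv:2309.13791.
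\bibitem{BSWX} S. Bai, E. Shelukhin, N. Wilkins and G. Xu, \emph{Quantum Steenrod powers and Hamiltonian maps}, arXiv:2607.25960.
\bibitem{BX1} S. Bai and G. Xu, \emph{Franks' dichotomy for toric manifolds, Hofer--Zehnder conjecture, and pseudo-rotations beyond spheres}, arXiv:2309.07991.
\bibitem{BX2} S. Bai and G. Xu, \emph{Integral Hamiltonian Floer theory: Foundations}, arXiv:2606.15847.
\bibitem{CGG} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, \emph{Filtered symplectic homology and closed Reeb orbits}, arXiv:2606.13372.
\bibitem{Fr} J. Franks, \emph{Geodesics on $S^2$ and periodic points of annulus homeomorphisms}, Invent. Math. 108 (1992).
\bibitem{FH} J. Franks and M. Handel, \emph{Periodic points of Hamiltonian surface diffeomorphisms}, Geom. Topol. 7 (2003).
\bibitem{Gi} V. L. Ginzburg, \emph{The Conley conjecture}, Ann. of Math. 172 (2010).
\bibitem{GG1} V. L. Ginzburg and B. Z. G\"urel, \emph{Action and index spectra and periodic orbits in Hamiltonian dynamics}, Geom. Topol. 13 (2009).
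\bibitem{GG2} V. L. Ginzburg and B. Z. G\"urel, \emph{Local Floer homology and the action gap}, J. Symplectic Geom. 8 (2010).
\bibitem{GS} V. L. Ginzburg and J. Shon, \emph{On the filtered symplectic homology of prequantization bundles}, Internat. J. Math. 29 (2018).
\bibitem{Gu} B. Z. G\"urel, \emph{Periodic orbits of Hamiltonian systems linear and hyperbolic at infinity}, Pacific J. Math. 271 (2014).
\bibitem{He} D. Hein, \emph{The Conley conjecture for irrational symplectic manifolds}, J. Symplectic Geom. 10 (2012).
\bibitem{Hi} N. Hingston, \emph{Subharmonic solutions of Hamiltonian equations on tori}, Ann. of Math. 170 (2009).
\bibitem{HS} H. Hofer and D. Salamon, \emph{Floer homology and Novikov rings}, in: The Floer memorial volume, Birkh\"auser, 1995.
\bibitem{HZ} H. Hofer and E. Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.
\bibitem{Ki} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.
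\bibitem{KS} A. Kislev and E. Shelukhin, \emph{Bounds on spectral norms and barcodes}, Geom. Topol. 25 (2021).
\bibitem{Ma} L. Masci, \emph{A Poincar\'e--Birkhoff theorem for asymptotically unitary Hamiltonian diffeomorphisms}, preprint, 2024.
\bibitem{Po} M. Po\'zniak, \emph{Floer homology, Novikov rings and clean intersections}, Amer. Math. Soc. Transl. Ser. 2, 196 (1999).
\bibitem{RZ1} A. F. Ritter and F. \v{Z}ivanovi\'c, \emph{Filtrations on quantum cohomology from the Floer theory of $\C^*$-actions}, arXiv:2304.13026.
\bibitem{RZ2} A. F. Ritter and F. \v{Z}ivanovi\'c, \emph{Filtrations on quantum cohomology via Morse--Bott--Floer spectral sequences}, arXiv:2304.14384.
\bibitem{RZ3} A. F. Ritter and F. \v{Z}ivanovi\'c, \emph{Filtrations on equivariant quantum cohomology and Hilbert--Poincar\'e series}, arXiv:2410.17237.
\bibitem{SZ} D. Salamon and E. Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. 45 (1992).
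\bibitem{Sc} M. Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. 193 (2000).
\bibitem{Se} P. Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom. Funct. Anal. 25 (2015).
\bibitem{Sh1} E. Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. 195 (2022).
\bibitem{Sh2} E. Shelukhin, \emph{A symplectic Hilbert--Smith conjecture}, preprint, 2024.
\bibitem{ShZ} E. Shelukhin and J. Zhao, \emph{The $\Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology}, J. Symplectic Geom. 19 (2021).
\bibitem{Va} U. Varolgunes, \emph{Mayer--Vietoris property for relative symplectic cohomology}, Geom. Topol. 25 (2021).
\bibitem{Vi} C. Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. 292 (1992).
\end{thebibliography}

\end{document}
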